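\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{\mathcal T}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dm}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
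\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A characterisation of complete pairs of inner functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs of inner functions $\vartheta,\varphi$ whose integer
powers span a weak-$^*$ dense subspace of $L^\infty(\T)$. Density holds if and
only if no finite alternating sum of distinct Poisson kernels annihilates these
powers. Apart from one degenerate case, it is also equivalent to the existence
of a harmonic function $u:\D\to[0,1]$ such that $u$ has sum at most $1$ on every
fibre of $\vartheta$ and $1-u$ has sum at most $1$ on every fibre of $\varphi$.
No regularity is assumed. The same conditions decide whether the non-negative
powers are complete in $H^p$, $1\le p<\infty$, and the codimension of the closed
span is always zero or infinite. As an application, we characterise the graphs
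of Cauchy transforms which form a Heisenberg uniqueness pair with the lattice
cross.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $\D$ for the unit disk and $\T$ for its boundary. Throughout, $\vartheta$
and $\varphi$ are non-constant \emph{inner} functions, that is, bounded analytic
functions on $\D$ whose boundary values are unimodular almost everywhere. We
call the pair $(\vartheta,\varphi)$ \emph{complete} if the functions
$\vartheta^m,\varphi^n$, $m,n\in\Z$, span a weak-$^*$ dense subspace of
$L^\infty(\T)$. Miheisi \cite{Mih} asked which pairs are complete. The purpose
of this paper is to answer that question.

The question grew out of a theorem of Hedenmalm and Montes-Rodr\'iguez
\cite{HM1} about the functions
\[
\phi_1(z)=\exp\Big(\lambda_1\frac{z+1}{z-1}\Big),\qquad
\phi_2(z)=\exp\Big(\lambda_2\frac{z-1}{z+1}\Big),\qquad \lambda_1,\lambda_2>0.
\]

\begin{theoremA}[Hedenmalm--Montes-Rodr\'iguez]\label{thm:HM}
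The pair $(\phi_1,\phi_2)$ is complete exactly when $\lambda_1\lambda_2\le\pi^2$.
\end{theoremA}

\noindent
The same threshold governs the non-negative powers in $H^\infty$
\cite{HM2,HM3}, and it had appeared in the work of Matheson and Stessin
\cite{MS} on the algebra generated by $\phi_1$ and $\phi_2$. Beyond the
threshold the closed span has infinite codimension, by a theorem of
Canto-Mart\'in, Hedenmalm and Montes-Rodr\'iguez \cite{CHM}. For general inner
functions, the following sufficient condition was found in \cite{Mih}.

\begin{theoremA}[Miheisi]\label{thm:Mih}
If $\vartheta$ and $\varphi$ have degree at least $3$, are univalent on
complementary open arcs of $\T$, and are continuous at the ends of these arcs,
then $(\vartheta,\varphi)$ is complete.
\end{theoremA}

\subsection{Main results}

There is an elementary obstruction to completeness. A \emph{bolt} of length
$n\ge0$ is a sequence $z_0,\dots,z_n$ in $\D$, with $z_{j-1}\ne z_j$, whose steps
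are labelled alternately by $\vartheta$ and $\varphi$ (starting with either), so
that the function labelling a step takes the same value at both of its ends. The
bolt is \emph{closed} if $n\ge2$ is even, $z_n=z_0$, and $z_1,\dots,z_n$ are
distinct. If $P_z$ denotes the Poisson kernel, a closed bolt produces the
non-zero function
\begin{equation}\label{eq:bolt}
\sum_{j=1}^n(-1)^jP_{z_j},
\end{equation}
which annihilates all the powers of $\vartheta$ and $\varphi$. Our main theorem
says that there is no other obstruction. Call the pair \emph{degenerate} if
$\vartheta$ and $\varphi$ are Blaschke products of degree $2$ with the same
critical point in $\D$.

\begin{theorem}\label{thm:main}
For non-constant inner functions $\vartheta$ and $\varphi$ the following are
equivalent:
\begin{enumerate}[label=(\arabic*),itemsep=2pt]
\item\label{c:complete} the pair $(\vartheta,\varphi)$ is complete;
\item\label{c:bolt} there is no closed bolt in $\D$;
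\item\label{c:polar} some relatively closed subset of $\D$ of logarithmic
capacity zero meets every closed bolt;
\item\label{c:harmonic} the pair is not degenerate, and there is a harmonic
function $u:\D\to[0,1]$ such that, counting multiplicities,
\begin{equation}\label{eq:main}
\sum_{\vartheta(w)=a}u(w)\le1,\qquad \sum_{\varphi(w)=a}(1-u(w))\le1
\qquad\text{for all }a\in\D.
\end{equation}
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:boundary} below, \eqref{eq:main} says that the boundary values
of $u$ satisfy
\begin{equation}\label{eq:boundary}
\int_\T u\,|\vartheta'|\,(g\circ\vartheta)\le\int_\T g,\qquad
\int_\T (1-u)\,|\varphi'|\,(g\circ\varphi)\le\int_\T g
\qquad\text{for all }g\ge0.
\end{equation}
When $u$ is the characteristic function of an arc we recover Theorem
\ref{thm:Mih}, with no hypothesis at the endpoints. In the other direction, the
choice $g=1$ shows that every complete pair satisfies
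\[
\int_\T\min(|\vartheta'|,|\varphi'|)\le2.
\]
For $(\phi_1,\phi_2)$ this integral equals $2\sqrt{\lambda_1\lambda_2}/\pi$, and
we obtain the threshold of Theorem \ref{thm:HM}.

One might expect that it is enough to replace the arcs in Theorem \ref{thm:Mih}
by measurable sets. However, intermediate values of $u$ cannot be avoided.

\begin{proposition}\label{prop:example}
There is a complete pair of Blaschke products for which every solution $u$ of
\eqref{eq:main} has boundary value $1/2$ on a set of positive measure.
\end{proposition}

Bolts (or lightning bolts) are classical in approximation by sums of two
algebras; see Marshall and O'Farrell \cite{MO}. In that generality the absence of
closed bolts does not imply density. They also occur in the study of extreme
doubly stochastic measures \cite{HW}, which need not be carried even by
countably many graphs \cite{Los}. Theorem \ref{thm:main} is therefore a rigidity
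property of analytic functions. It shows in particular that completeness is
insensitive to the topology.

\begin{corollary}\label{cor:Hp}
Let $X$ be $H^p$ with $1\le p<\infty$, or $BMOA$ with its weak-$^*$ topology, or
the space of all analytic functions on $\D$ with locally uniform convergence.
The span of $\{\vartheta^m,\varphi^n:m,n\ge0\}$ is dense in $X$ if and only if
$(\vartheta,\varphi)$ is complete. Otherwise its closure has infinite codimension
in $X$, and so does the weak-$^*$ closed span of all the integer powers in
$L^\infty(\T)$.
\end{corollary}

\begin{proof}
If the pair is complete, apply the Riesz projection. If not, then
\ref{c:polar} fails, so no finite set meets every closed bolt. Hence there are
infinitely many disjoint closed bolts, and the corresponding functionals
\eqref{eq:bolt} are linearly independent.
\end{proof}

\noindent
We make no claim that these conditions imply weak-$^*$ density in $H^\infty$.

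\subsection{Heisenberg uniqueness pairs}

For a curve $\Gamma\subseteq\R^2$, let $AC(\Gamma,\calX)$ be the space of finite
measures $\mu$ on $\Gamma$, absolutely continuous for arc length, whose Fourier
transform $\int e^{-i\pi x\cdot\xi}\dm\mu(x)$ vanishes on the lattice cross
$\calX=\{(m,n)\in\Z^2:mn=0\}$. In the terminology of \cite{HM1},
$(\Gamma,\calX)$ is a \emph{Heisenberg uniqueness pair} when this space is
trivial. Much of the later work keeps the hyperbola and varies the cross; see
\cite{Wan} and its references. In \cite{Mih} the hyperbola is replaced by the
graph of
\[
F_\nu(t)=\int\frac{\dm\nu(s)}{t-s},
\]
and for $\nu$ supported in $(-1,1)$ a sufficient condition is given, which is
also necessary when $\nu$ is even. We obtain a criterion without these
restrictions.

\begin{theorem}\label{thm:HUP}
Let $\nu\neq0$ be a finite positive measure on $\R$ whose closed support has
length zero, and let $\Gamma=\{(t,F_\nu(t)):t\notin\supp\nu\}$. Then
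$(\Gamma,\calX)$ is a Heisenberg uniqueness pair if and only if there is a
measurable $u:\R\to[0,1]$ such that
\[
\sum_{t\in s+2\Z}u(t)\le1,\qquad
\sum_{t\notin\supp\nu,\ F_\nu(t)\in s+2\Z}(1-u(t))\le1
\]
for almost every $s\in\R$. Otherwise $AC(\Gamma,\calX)$ is infinite-dimensional.
\end{theorem}

\begin{proof}
Projection to the first coordinate identifies $AC(\Gamma,\calX)$ with the space
of functions in $L^1(\R)$ annihilating the powers of $e^{i\pi t}$ and
$e^{-i\pi F_\nu(t)}$. These two functions form a non-degenerate pair of inner
functions in the upper half plane, and both are analytic across
$\R\setminus\supp\nu$. A change of variables turns the conformally invariant
condition \eqref{eq:boundary} into the stated inequalities. Now apply Theorem
\ref{thm:main} and Corollary \ref{cor:Hp}.
\end{proof}

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects background material. The implication
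\ref{c:polar}$\Rightarrow$\ref{c:harmonic} takes up the next three sections. In
Section \ref{sec:local} we show that conformal maps close to the identity satisfy
a relation, unless some non-trivial composition of them has a fixed point. In
Section \ref{sec:growth} we deduce that, in the absence of closed bolts, the
bolts inside a compact set grow subexponentially. This gives measurable
approximate solutions of \eqref{eq:main}, which are made harmonic in Section
\ref{sec:harmonic} by averaging along Brownian paths. The implication
\ref{c:harmonic}$\Rightarrow$\ref{c:complete} is proved in Sections
\ref{sec:counting} and \ref{sec:proof}. It uses the transfer operator approach of
\cite{HM1,Mih} and the counting functions of \cite{Mih}, with potential theory
taking the place of the analysis at the endpoints. Proposition
\ref{prop:example} is proved in Section \ref{sec:example}.

\subsection{Basic notation and conventions}

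\begin{enumerate}[label=\arabic*.,leftmargin=*,itemsep=3pt]
\item In estimates, $C$ and $c$ are positive constants which may vary from line
to line.
\item $D(z,r)$ is the open disk with centre $z$ and radius $r$, and
$\D_r=D(0,r)$. The upper half plane is $\C_+$. Integrals over $\T$ are taken with
respect to normalised length, and $\mathrm dA$ is area measure.
\item $G(z,w)=\log|(1-\overline wz)/(z-w)|$ is the Green function, and
$G_\mu=\int G(\cdot,w)\dm\mu(w)$ is the \emph{potential} of a positive measure
$\mu$.
\item Every statement about $\vartheta$ and $u$ has a counterpart for $\varphi$
and $1-u$, which we use without further comment.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Inner functions}

Let $\calE_\vartheta$ be the set of $a\in\D$ for which
$(\vartheta-a)/(1-\overline a\vartheta)$ is not a Blaschke product. By Frostman's
theorem it has capacity zero, and so area zero. For $\zeta\in\T$ let
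$|\vartheta'(\zeta)|\in(0,\infty]$ be the modulus of the angular derivative, taken
to be $\infty$ where there is none. For a Blaschke product it is the sum of the
Poisson kernels of the zeros \cite{AC}. Thus, for $a\notin\calE_\vartheta$,
\begin{equation}\label{eq:frostman}
G(\vartheta(z),a)=\sum_{\vartheta(w)=a}G(z,w),\qquad
|\vartheta'|\,(P_a\circ\vartheta)=\sum_{\vartheta(w)=a}P_w\quad\text{a.e. on }\T.
\end{equation}
If $f$ is integrable or non-negative on $\T$, define $\vartheta_*f$ by
$\int_\T(\vartheta_*f)g=\int_\T f\,(g\circ\vartheta)$. L\"owner's lemma states
that $\vartheta_*P_z=P_{\vartheta(z)}$.

If $u:\D\to[0,1]$ is continuous, the sums in \eqref{eq:main} are lower
semicontinuous in $a$, by Rouch\'e's theorem. It is therefore enough to check
\eqref{eq:main} for a dense set of $a$.

\begin{lemma}\label{lem:boundary}
For harmonic $u:\D\to[0,1]$, conditions \eqref{eq:main} and \eqref{eq:boundary}
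are equivalent, with the convention $0\cdot\infty=0$.
\end{lemma}

\begin{proof}
The first inequality of \eqref{eq:boundary} says that
$h=\vartheta_*(u|\vartheta'|)\le1$. This holds if and only if $\int_\T hP_a\le1$
for all $a\notin\calE_\vartheta$, and for such $a$ we have
$\int_\T hP_a=\sum_{\vartheta(w)=a}u(w)$ by \eqref{eq:frostman}.
\end{proof}

\subsection{Bolts and holonomy}\label{subsec:bolts}

Given $\Omega\subseteq\D$, form a bipartite multigraph whose vertex set consists
of two copies of $\D$, and in which each $z\in\Omega$ is an \emph{edge} joining
$\vartheta(z)$ in the first copy to $\varphi(z)$ in the second. Bolts in $\Omega$
are the non-backtracking sequences of edges, and closed bolts are the cycles. If
$\Omega$ contains no closed bolt, the graph is a forest. Two points $z,w$ are then
joined by at most one bolt in $\Omega$, whose length we denote by $d(z,w)$.

If $\vartheta(z)=\vartheta(z')$ and neither point is critical, there is a unique
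conformal germ $\tau$ with $\tau(z)=z'$ and $\vartheta\circ\tau=\vartheta$. As in
\cite{Mih}, we call it a \emph{local invariant}. The \emph{holonomy} of a bolt
$z_0,\dots,z_n$ which avoids the critical points is the composition of the local
invariants of its steps. It sends $z_0$ to $z_n$. Any composition of local
invariants is the holonomy of a bolt, as one sees by merging consecutive steps
with the same label and deleting trivial steps.

\subsection{Brownian motion}

Under $\PP_z$, let $B_t$ be planar Brownian motion started at $z$, and let
$\sigma_r$ be its exit time from $\D_r$. Almost surely, $B$ avoids a given set of
capacity zero at all positive times, and $p(B_t)\to0$ as $t\uparrow\sigma_1$ if
$p$ is a bounded potential. For these facts, and for the potential theory used
below, see \cite{Doob}.

\begin{lemma}\label{lem:lift}
Let $w_1,\dots,w_k$ be distinct non-critical points of $\vartheta$ with the same
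image $a$. On some probability space there are a Brownian motion $Y$ started at
$a$, with exit time $t_\infty$ from $\D$, and continuous paths
$Z^j:[0,t_\infty)\to\D$ such that
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item almost surely, for every $t<t_\infty$, the points $Z^1_t,\dots,Z^k_t$ are
distinct and $\vartheta(Z^j_t)=Y_t$;
\item each $Z^j$, reparametrised by the clock
$\int_0^t|\vartheta'(Z^j_s)|^{-2}\dm s$, is a Brownian motion started at $w_j$
and run until it leaves $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conformal invariance, $\vartheta$ maps a Brownian motion from $w_j$, run until
time $\sigma_1$, to a time-changed Brownian motion from $a$. Since $\vartheta$ is
inner, the latter is run exactly until it leaves $\D$. This defines a joint law
for $(Y,Z^j)$ in which the law of $Y$ does not depend on $j$. Take the $Z^j$ to be
conditionally independent given $Y$. Almost surely they avoid the critical
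points. The set of times at which two of them agree is then open and closed, and
so it is empty.
\end{proof}

\section{Pseudogroups without fixed points}\label{sec:local}

By a \emph{pseudogroup} we mean a family of conformal germs in $\C$ which is
closed under composition and inversion. A map belongs to it if all its germs do.
We call the pseudogroup \emph{free} if every germ in it which fixes its base point
is the identity. Two maps of a free pseudogroup defined on the same disk agree
either everywhere or nowhere.

Write $[g,h]=g\circ h\circ g^{-1}\circ h^{-1}$ and $g^h=h^{-1}\circ g\circ h$, and
let $g^{\langle k\rangle}$ be the $k$th iterate of $g$. Put $v_g=g-\Id$ and
$\norm g_r=\sup_{\D_r}|v_g|$. The pull-back of a holomorphic vector field $X$ is
$h^*X=(X\circ h)/h'$. The aim of this section is the following result.

\begin{proposition}\label{prop:local}
There is an absolute constant $\eps_0>0$ with the following property. If
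$a,b,c,d$ are maps on $\D$ which belong to a free pseudogroup and satisfy
$\norm{\cdot}_1\le\eps_0$, then $[[a,b],[c,d]]=\Id$ on $\D_{1/2}$.
\end{proposition}

The use of iterated commutators to approach the identity is due to Zassenhaus
and, for pseudogroups, to Ghys \cite{Ghys}. Limiting vector fields were used by
Nakai \cite{Nak} for groups of germs with a common fixed point. Here there is no
fixed point at which to renormalise, so we need a lower bound for the commutators
as well as an upper bound.

The upper bound is standard. If $\norm g_r,\norm h_r\le\eps$ and $\eps/\delta$ is
small, then by Rouch\'e's theorem and the Cauchy estimates, words of a given
length in $g,h$ are defined on $\D_{r-\delta}$, and
\begin{equation}\label{eq:comm}
\norm{g^h}_{r-\delta}\le2\norm g_r,\qquad
\norm{[g,h]}_{r-\delta}\le C\eps^2/\delta.
\end{equation}

\begin{lemma}\label{lem:lower}
Let $W$ be a word in the second derived subgroup of the free group on four
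letters. There is $\eps(W)>0$ such that, whenever $Q$ is a quadruple of maps in a
free pseudogroup with $\norm\cdot_{1/2}\le\eps(W)$ and $g=W(Q)$, we have
\[
|[g,g^h](0)|\ge|g(0)|^4\quad\text{for some }h\in Q.
\]
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $\norm\cdot_{1/2}\le\eps\to0$.
Put $\eta=|g(0)|$, so that $0<\eta\le C\eps$, and $\delta=1/\log(1/\eps)$. Write
$F=O^*(\eta^k)$ if $\sup_{|z|\le R\delta}|F|\le\eta^{k-o(1)}$ along the sequence,
for each fixed $R$. Since $1/\delta=\eta^{-o(1)}$ and $\eps=o(\delta)$, such an
estimate is preserved by differentiation, and by composition with the members of
$Q$ and their inverses.

By freeness $v=v_g$ has no zeros. Harnack's inequality for $\log(1/|v|)$ gives
$v=O^*(\eta)$ and $1/v=O^*(\eta^{-1})$. Fix $h\in Q$. The commutator $[g,g^h]$ is
the identity or has no fixed point, so in the same way
\begin{equation}\label{eq:almost}
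g\circ g^h-g^h\circ g=O^*(\eta^4).
\end{equation}
Let $X=v-vv'/2$ and $Y=h^*X$. Both are $O^*(\eta)$, and their reciprocals are
$O^*(\eta^{-1})$. Taylor's formula gives
\[
g=\Id+X+\tfrac12XX'+O^*(\eta^3),\qquad g^h=\Id+Y+\tfrac12YY'+O^*(\eta^3).
\]
With $w=g^h-\Id$ and $J=X'Y-XY'$, it follows that
\begin{align*}
g\circ g^h-g^h\circ g&=v'w-w'v+\tfrac12(v''w^2-w''v^2)+O^*(\eta^4)\\
&=J+\tfrac12\big((X+Y)J\big)'+O^*(\eta^4).
\end{align*}
Starting from $J=O^*(\eta^2)$ and using \eqref{eq:almost} twice, we get
$J=O^*(\eta^4)$. Hence $(X/Y)'=O^*(\eta^2)$, and $X/Y=\alpha_h+O^*(\eta^2)$ for a
constant $\alpha_h$ with $\alpha_h^{\pm1}=O^*(1)$.

Let $\xi$ be a primitive of $1/X$. Then
$(\xi\circ h)'=1/Y=\alpha_h\xi'+O^*(\eta)$, so
\[
\xi\circ h^{\pm1}=A_h^{\pm1}\circ\xi+O^*(\eta)
\]
for an affine map $A_h$ with slope $\alpha_h$. This holds for every $h\in Q$. The
second derived subgroup of the affine group is trivial, so composing these
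relations according to $W$ yields $\xi\circ g=\xi+O^*(\eta)$. But
$\xi\circ g-\xi=v/X+O^*(\eta)=1+O^*(\eta)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Suppose that $g_0=[[a,b],[c,d]]$ is not the identity. Then $g_0(0)\ne0$.

\textbf{Step 1: a sequence which tends to the identity, but not too fast.}
Put $r_n=\frac12+2^{-n-1}$, $\eps_n=4^{-n}\eps_0$ and $Q_0=(a,b,c,d)$. Suppose
$Q_n$ is a quadruple with $\norm\cdot_{r_n}\le\eps_n$, and let $g_n$ be its double
commutator, formed as above. Two applications of Lemma \ref{lem:lower} give
$h,k\in Q_n$ such that $f=[g_n,g_n^h]$ satisfies
\[
|[f,f^k](0)|\ge|f(0)|^4\ge|g_n(0)|^{16}.
\]
Only five words $W$ are involved, so this is legitimate if $\eps_0$ is small. Set
\[
Q_{n+1}=\big(g_n,\ g_n^h,\ g_n^k,\ (g_n^h)^k\big).
\]
Then $g_{n+1}=[f,f^k]$, and by \eqref{eq:comm} the members of $Q_{n+1}$ satisfy
$\norm\cdot_{r_{n+1}}\le C2^n\eps_n^2\le\eps_{n+1}$.

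Thus the functions $v_n=g_n-\Id$ are zero-free and tend to zero uniformly on
$\D_{1/2}$, and $\ell_n=\log(1/|v_n(0)|)$ satisfies $\ell_{n+1}\le16\ell_n$. By
Harnack's inequality,
\begin{equation}\label{eq:harnack}
e^{-3\ell_n}\le|v_n|\le e^{-\ell_n/3},\qquad |v_n'/v_n|\le C\ell_n
\qquad\text{on }\D_{1/4}.
\end{equation}

\textbf{Step 2: the sequence $v_n'/v_n$ is locally bounded on $\D_{1/4}$.}
We rescale as in Zalcman's lemma. If the claim fails, then along a subsequence
\[
M_n=\max_{|z|\le1/4}\big(\tfrac14-|z|\big)|v_n'(z)/v_n(z)|\to\infty.
\]
Let the maximum be attained at $z_n$, and put $\kappa_n=v_n(z_n)/v_n'(z_n)\to0$.
For $|\zeta|<M_n$ the function $\kappa_n(v_n'/v_n)(z_n+\kappa_n\zeta)$ is bounded
by $(1-|\zeta|/M_n)^{-1}$, and it equals $1$ at $\zeta=0$. By Liouville's theorem
it tends to $1$. So, locally uniformly on $\C$,
\[
v_n(z_n+\kappa_n\zeta)/v_n(z_n)\to e^\zeta.
\]
Let $m=m(n)$ be the least index with $\ell_m\ge6\log(1/|\kappa_n|)$. For large
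$n$, Step 1 gives $\ell_m\le96\log(1/|\kappa_n|)$. From \eqref{eq:harnack} we get
\[
|\kappa_n|^{288}\le|v_m(z_n)|\le|\kappa_n|^2,\qquad
\frac{v_m(z_n+\kappa_n\zeta)}{v_m(z_n)}\to1,\qquad
|v_n(z_n)|\le e^{-c/|\kappa_n|}.
\]
Hence the integer part $k_n$ of $|v_m(z_n)/v_n(z_n)|$ tends to infinity, and we
may assume that $k_nv_n(z_n)/v_m(z_n)\to\alpha\in\T$. For bounded $\zeta$, the
first $k_n$ iterates of $g_n$ move the point $z_n+\kappa_n\zeta$ by only
$O(|\kappa_n|^2)$. Therefore
\[
\frac{(g_n^{\langle k_n\rangle}-g_m)(z_n+\kappa_n\zeta)}{v_m(z_n)}
\to\alpha e^\zeta-1
\]
locally uniformly. By Hurwitz's theorem, $g_n^{\langle k_n\rangle}$ and $g_m$
agree at an isolated point for large $n$. This contradicts freeness.

\textbf{Step 3: an invariant vector field.}
By Step 2, a subsequence of $e^{\ell_n}v_n$ converges on $\D_{1/4}$ to a zero-free
function $X$. For $j\le2$ let $V_j$ be the real span of the fields $h^*X$ on
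$\D_{1/5}$, where $h$ runs over the compositions of at most $j$ members of $Q_0$.
An integer combination $\sum k_h\,h^*X$ is the limit of $e^{\ell_n}(f_n-\Id)$,
where $f_n$ is the composition of the maps $(g_n^h)^{\langle k_h\rangle}$. By
freeness and Hurwitz's theorem, it is zero-free or identically zero. The same
follows for rational combinations, and then for real ones. So evaluation at $0$
is injective on $V_2$, and $\dim_\R V_2\le2$. Consequently $V_0=V_1$ or
$V_1=V_2$, and in both cases $h^*V_1=V_1$ for all $h\in Q_0$.

If $V_1\subseteq\C X$, put $U=X$. Otherwise take a basis $X,Y$ of $V_1$ and put
$U=X'Y-XY'\not\equiv0$. Pull-back respects this bracket, so in both cases $h^*U$
is a non-zero constant multiple of $U$ for each $h\in Q_0$.

For $n\ge1$, each member of $Q_n$ is a word in $Q_0$ lying in the commutator
subgroup. When this word is applied to a point, all the intermediate points stay
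within $C\sum_j\eps_j\le C\eps_0$ of it. So the members of $Q_n$ preserve $U$ on
$\D_{1/8}$. Choose a disk in $\D_{1/8}$ on which a primitive of $1/U$ is a
conformal coordinate. For large $n$ the members of $Q_n$ are small translations in
this coordinate, and so $g_n=\Id$. This contradicts Step 1.
\end{proof}

\section{Growth of bolts}\label{sec:growth}

In this section and the next we assume condition \ref{c:polar} of Theorem
\ref{thm:main}. Let $\Omega$ be obtained from $\D$ by removing the exceptional set
in \ref{c:polar} and the critical points of $\vartheta$ and $\varphi$. Then
$\Omega$ is open, $\D\setminus\Omega$ has capacity zero, and the graph of
\S\ref{subsec:bolts} is a forest. The holonomies of bolts in $\Omega$ form a
pseudogroup. It is free, because a bolt from a point to itself has length zero.

Fix a compact set $K\subseteq\Omega$. We will prove the following.

\begin{proposition}\label{prop:weights}
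For each $\eps>0$ there are bounded Borel functions $\rho:K\to[1,\infty)$ and
$\chi:K\to[0,1]$ such that, for distinct points $w_1,\dots,w_k\in K$ in one fibre
of $\vartheta$,
\begin{equation}\label{eq:weights}
\frac{\rho(w_i)}{|\vartheta'(w_i)|^2}\le
e^\eps\frac{\rho(w_j)}{|\vartheta'(w_j)|^2}\quad\text{for all }i,j,
\qquad \sum_{j=1}^k\chi(w_j)\le e^{2\eps},
\end{equation}
and the same holds with $\varphi$ and $1-\chi$ in place of $\vartheta$ and $\chi$.
\end{proposition}

We start with a distortion estimate. The local invariant $\tau$ of a step from
$z\in K$ to $z'\in K$ is univalent on a disk of fixed radius about $z$. We can
choose the radius so that this disk and its image lie in $\Omega$, and so that
$|\tau'|^{\pm1}$ and $|\tau''|$ are bounded there by a constant depending only on
$K$. Given a bolt $z_0,\dots,z_n$ in $K$, let $\gamma_j$ be the holonomy from $z_0$
to $z_j$, and put $\Sigma=\sum_{j=0}^n|\gamma_j'(z_0)|$. Induction on $j$ shows that
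every $\gamma_j$ is defined and univalent on $D(z_0,c/\Sigma)$, where
\begin{equation}\label{eq:distortion}
\Big|\log\frac{\gamma_j'(z)}{\gamma_j'(z_0)}\Big|\le C\Sigma|z-z_0|\le\log2.
\end{equation}
For $z$ in this disk, $\gamma_0(z),\dots,\gamma_n(z)$ is a bolt in $\Omega$.

The next lemma is a closing argument of a kind familiar from the work of
Sacksteder and Pliss.

\begin{lemma}\label{lem:derivative}
For each $\eps>0$ there is $C_\eps$ such that
$|\gamma_n'(z_0)|^{\pm1}\le C_\eps e^{\eps n}$ for every bolt $z_0,\dots,z_n$ in
$K$.
\end{lemma}

\begin{proof}
Put $x_j=-\log|\gamma_j'(z_0)|-\eps j$. Bolts can be reversed, so it suffices to
bound $x_n$ from above. Call $j$ good if $x_i\ge x_j$ for $j\le i\le n$. We have
$x_0=0$ and $|x_{j+1}-x_j|\le C$. For $0\le t<x_n$, the last index with $x_j\le t$
is good and has $x_j>t-C$. So there are at least $x_n/C$ good indices.

By \eqref{eq:distortion} there is $r=r(K,\eps)>0$ such that, for good $j$ and
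$i>j$, the holonomy from $z_j$ to $z_i$ maps $D(z_j,r)$ into
$D(z_i,2re^{-\eps(i-j)})$. If $x_n$ is large enough, there are good indices $j<i$
with $|z_i-z_j|<r/4$ and $e^{-\eps(i-j)}<1/8$. The holonomy then maps $D(z_j,r)$
into $D(z_j,r/2)$. It has a fixed point and is not the identity, contrary to
freeness.
\end{proof}

\begin{lemma}\label{lem:count}
For each $\eps>0$ there is $C_\eps$ such that at most $C_\eps e^{\eps n}$ bolts of
length $n$ in $K$ start at any given point.
\end{lemma}

\begin{proof}
Choose an integer $L$ with $7^{1/L}<e^{\eps/4}$. There is $c_L>0$ such that distinct
points joined by a bolt in $K$ of length at most $2L$ are at least $c_L$ apart.
Otherwise, by compactness, a single composition of local invariants would fix a
point and move points arbitrarily close to it.

Suppose the lemma fails. The functions $\vartheta$ and $\varphi$ have bounded
valence on $K$, so for arbitrarily large $n$ some $z_0$ is the starting point of at
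least $e^{\eps n}$ bolts of length $n$ in $K$. By Lemma \ref{lem:derivative} they all
satisfy $|\gamma_j'(z_0)|^{\pm1}\le\Lambda$ for $j\le n$, where $\Lambda=e^{o(n)}$.
Put $r=1/(n^3\Lambda)$. By \eqref{eq:distortion}, the sets $\gamma_j(D(z_0,r))$
have diameter $O(n^{-3})$, and the full holonomy $\gamma=\gamma_n$ satisfies
\[
\gamma(z_0+r\zeta)=\gamma(z_0)+r\gamma'(z_0)\big(\zeta+O(n^{-2})\big),
\qquad|\zeta|<1.
\]
Divide the bolts into $e^{o(n)}$ classes so that any two holonomies
$\gamma,\tilde\gamma$ in one class satisfy
\[
|\gamma(z_0)-\tilde\gamma(z_0)|\le r/(n\Lambda),\qquad
|\gamma'(z_0)/\tilde\gamma'(z_0)-1|\le1/n.
\]
Then $\tilde\gamma^{-1}\circ\gamma$ is defined on $D(z_0,r/2)$ and moves points by
$O(r/n)$.

For large $n$, some class has more than $7^{n/L+1}$ members. Cut its bolts into
blocks of $L$ steps, the last block possibly shorter. Some initial segment must
have at least eight different continuations through the next block. So there are
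eight bolts in the class, with holonomies $\beta_1,\dots,\beta_8$, and an index
$m>0$, such that their $m$th points are pairwise at least $c_L$ apart. Their final
points are close together, so $m<n$.

After rescaling $D(z_0,r/2)$ to $\D$, Proposition \ref{prop:local} applies to
\[
a=\beta_2^{-1}\beta_1,\qquad b=\beta_4^{-1}\beta_3,\qquad
c=\beta_6^{-1}\beta_5,\qquad d=\beta_8^{-1}\beta_7.
\]
Thus $[[a,b],[c,d]]$ fixes $z_0$. Written out, this map has $32$ factors,
alternately of the forms $\beta_i$ and $\beta_i^{-1}$, and adjacent factors have
different indices. Let $x_0=z_0,x_1,\dots,x_{32}=z_0$ be the successive images of
$z_0$. The bolt from $x_{k-1}$ to $x_k$ is a small perturbation of one of our
eight bolts, or of its reverse. Let $p_k$ be its point which corresponds to the
index $m$. Then $p_k\ne p_{k+1}$, while $d(x_k,p_k)=d(x_k,p_{k+1})$.

All these points are edges of one tree. Removing the edge $p_k$ splits the tree in
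two. Let $H_k$ be the part containing $x_k$; it does not contain $x_{k-1}$. Neither
of $p_k,p_{k+1}$ lies on the bolt from $x_k$ to the other, so $p_{k+1}\in H_k$ and
$p_k\notin H_{k+1}$. Hence $H_{k+1}\cup\{p_{k+1}\}$ is connected, avoids $p_k$ and
meets $H_k$, which gives $H_{k+1}\subseteq H_k$. Thus $x_{32}\in H_1$, whereas
$x_0\notin H_1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
For $z\in K$, let $w$ run over the endpoints of the bolts in $K$ which start at $z$,
including $w=z$, and let $\gamma_{z,w}$ be the holonomy. Put
\[
\rho(z)=\sum_we^{-\eps d(z,w)}|\gamma_{z,w}'(z)|^2,\qquad
N(z)=\sum_we^{-\eps d(z,w)}.
\]
These Borel functions are bounded, by Lemmas \ref{lem:derivative} and
\ref{lem:count}. Let $N_\vartheta(z)$ and $N_\varphi(z)$ be the parts of $N(z)$
coming from bolts whose first step is labelled $\vartheta$ and $\varphi$
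respectively. Set $\chi=(\frac12+N_\varphi)/N$, so that
$1-\chi=(\frac12+N_\vartheta)/N$.

If $w_1,\dots,w_k$ lie in one fibre of $\vartheta$, then
$|d(w_i,\cdot)-d(w_j,\cdot)|\le1$. The first inequality in \eqref{eq:weights}
follows from the chain rule. In a forest, the sets of points $w$ which contribute
to the numerators of $\chi(w_1),\dots,\chi(w_k)$ are disjoint. So these numerators
have sum at most $e^\eps N(w_1)$, and each denominator is at least
$e^{-\eps}N(w_1)$. The argument for $\varphi$ is the same.
\end{proof}

\section{Construction of the harmonic function}\label{sec:harmonic}

\begin{proposition}\label{prop:harmonic}
If condition \ref{c:polar} of Theorem \ref{thm:main} holds, there is a harmonic
function $u:\D\to[0,1]$ satisfying \eqref{eq:main}.
\end{proposition}

We will evaluate $\chi$ at a Brownian particle stopped at a late time. To preserve
\eqref{eq:weights}, all the paths of Lemma \ref{lem:lift} must be stopped at nearly
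the same moment, and $\rho$ provides the clock which achieves this.

\subsection{A reduction}

Let $\calU$ be the set of $u\in L^\infty(\D)$ with $0\le u\le1$ which satisfy
\eqref{eq:main} for almost every $a$. The condition for $\vartheta$ says that
$\sum_ju\circ g_j\le1$ almost everywhere, whenever $g_1,\dots,g_k$ are distinct
inverse branches of $\vartheta$ on a disk. So $\calU$ is weak-$^*$ compact.

Fix $\frac12<r_0<1$ and $0<\delta<\frac12$. We will construct Borel functions
$u_n:\D\to[0,1]$ with the following properties:
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item\label{i:near} $u_n$ is within $\delta$, in $L^1(\D_{r_0})$, of a harmonic
function;
\item\label{i:sum} for almost every $a$ and all distinct
$w_1,\dots,w_k\in\vartheta^{-1}(a)$ we have $\limsup_n\sum_ju_n(w_j)\le1$, and
likewise for $\varphi$ and $1-u_n$.
\end{enumerate}
This is enough. By \ref{i:sum} and Fatou's lemma, a weak-$^*$ cluster point $u$ of
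$(u_n)$ belongs to $\calU$. By \ref{i:near},
$|\int u\Delta\psi\dm A|\le\delta\norm{\Delta\psi}_\infty$ for test functions
$\psi$ on $\D_{r_0}$. Letting $r_0\to1$ and $\delta\to0$, and taking a cluster point
again, we get an element of $\calU$ which is harmonic by Weyl's lemma. It satisfies
\eqref{eq:main} for a dense set of $a$, and hence for all $a$.

\subsection{An invariant superharmonic function}

Exhaust $\Omega$ by compact sets $K_n$, each contained in the interior of the next.
Let $\rho_n,\chi_n$ be given by Proposition \ref{prop:weights} for $K_n$ and
$\eps=1/n$, and extend them by zero. Put
\[
A_t=A^{(n)}_t=\int_0^t\rho_n(B_s)\dm s,\qquad
s_{n,r}(z)=1-\E_z\exp(-A_{\sigma_r}),\quad z\in\D_r.
\]
The functions $s_{n,r}$ are superharmonic, take values in $[0,1]$ and increase with
$r$. Multiplying $\rho_n$ by a positive constant does not affect
\eqref{eq:weights}. For large $n$ the area of $\D_{r_0}\cap\operatorname{int}K_n$
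exceeds $\delta$, so we can choose the constant to make
\begin{equation}\label{eq:normal}
\int_{\D_{r_0}}s_{n,r_0}\dm A=\delta.
\end{equation}
From now on $r$ and $r'$ range over $r_0$ and the rationals in $(r_0,1)$. Bounded
families of superharmonic functions are relatively compact in $L^1_{\mathrm{loc}}$.
So, after passing to a subsequence, $s_{n,r}$ converges almost everywhere to a
superharmonic function $s_r$ for each $r$. The increasing limit
$s=\lim_{r\to1}s_r$ is superharmonic on $\D$, and $0<s\le1$ by \eqref{eq:normal}.

For the paths of Lemma \ref{lem:lift}, the functional $A$ takes the form
\[
A^j_t=\int_0^t\rho_n(Z^j_x)\,|\vartheta'(Z^j_x)|^{-2}\dm x.
\]
By \eqref{eq:weights},
\begin{equation}\label{eq:clocks}
\mathrm dA^i_t\le e^{1/n}\dm A^j_t\quad\text{as long as all the paths remain in }K_n.
\end{equation}
Suppose the paths start in $\Omega$, and let $t_*<t_\infty$ be a random time which
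does not depend on $n$. Almost surely the paths stay in $\Omega$. So the
probability that they remain in $K_n$ up to time $t_*$ tends to $1$ as
$n\to\infty$.

\begin{lemma}\label{lem:s}
The following statements hold:
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item $s(w_1)=s(w_2)$ if $w_1,w_2\in\Omega$ lie in one fibre of $\vartheta$ or of
$\varphi$;
\item if $s$ is constant, then $s\equiv1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\vartheta(w_1)=\vartheta(w_2)$, and suppose first that $s_{n,r}\to s_r$ at
both points for all large $r$. Let $t_*$ be the time at which $Z^1$ leaves $\D_r$,
and let $q(r')$ be the probability that $Z^2$ has left $\D_{r'}$ by then. Then
$q(r')\to0$ as $r'\to1$. By \eqref{eq:clocks} and the concavity of $1-e^{-x}$,
\[
s_{n,r'}(w_2)\ge e^{-1/n}s_{n,r}(w_1)-q(r')-o(1)\qquad(n\to\infty).
\]
Let $n\to\infty$, then $r'\to1$, then $r\to1$. We get $s(w_2)\ge s(w_1)$, and
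equality follows by symmetry. Thus $s\circ\tau=s$ almost everywhere for each local
invariant $\tau$. Both sides are superharmonic, so they agree everywhere.

(b) Let $s\equiv\alpha$. By Fubini's theorem there is $r_1\in(r_0,1)$ such that
$s_{n,r}\to s_r$ almost everywhere on the circle $|z|=r_1$, for each $r>r_1$. For
$z\in\D_{r_0}$ the strong Markov property gives
\begin{align*}
1-s_{n,r}(z)&=\E_z\big[\exp(-A_{\sigma_{r_1}})\big(1-s_{n,r}(B_{\sigma_{r_1}})\big)\big]\\
&\le(1-\alpha)(1-s_{n,r_0}(z))+\E_z|s_{n,r}(B_{\sigma_{r_1}})-\alpha|.
\end{align*}
Letting $n\to\infty$ and then $r\to1$, we find that
$1-\alpha\le(1-\alpha)(1-s_{r_0})$ almost everywhere on $\D_{r_0}$. Since $s_{r_0}$
has integral $\delta>0$, this forces $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harmonic}]
We construct functions $u_n$ satisfying \ref{i:near} and \ref{i:sum}.

\textbf{Case 1:} $s$ is not constant.

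Then $\sqrt s$ is superharmonic and not harmonic. Its Riesz decomposition is
$\sqrt s=H+p$, where $p$ is a strictly positive bounded potential and
\[
H(z)=\E_z\lim_{t\uparrow\sigma_1}\sqrt{s(B_t)}.
\]
By Lemma \ref{lem:lift}, $H$ inherits the invariance in Lemma \ref{lem:s}(a), and
hence so does $p$. Choose $0<\beta<\min_{|z|\le r_0}p$, and let $\sigma$ be the
first time that $B$ meets the relatively closed set $\{p\le\beta\}$. Since
$p(B_t)\to0$, we have $\sigma<\sigma_1$ almost surely. Put
\[
u_n(z)=\E_z\,\chi_n(B_\sigma).
\]
This function is harmonic on $\D_{r_0}$. If the paths of Lemma \ref{lem:lift} start
in $\Omega$, they all reach $\{p\le\beta\}$ at the same moment. They are then at
distinct points of one fibre, and these points lie in $K_n$ with probability
tending to $1$. So \ref{i:sum} follows from \eqref{eq:weights}.

\textbf{Case 2:} $s\equiv1$.

Put
\[
u_n(z)=\E_z\int_0^{\sigma_1}\chi_n(B_t)e^{-A_t}\dm A_t.
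\]
By the strong Markov property, $|u_n(z)-\E_zu_n(B_{\sigma_{r_0}})|\le s_{n,r_0}(z)$
on $\D_{r_0}$. So \ref{i:near} follows from \eqref{eq:normal}.

Let $w_1,\dots,w_k\in\Omega\cap\D_r$ be distinct points of a fibre of $\vartheta$,
and let $t_*$ be the largest of the exit times of the paths $Z^j$ from $\D_r$. If
all the paths remain in $K_n$ up to time $t_*$, then \eqref{eq:weights} and
\eqref{eq:clocks} give
\[
\sum_j\int_0^{t_*}\chi_n(Z_t^j)e^{-A^j_t}\dm A^j_t
\le e^{3/n}\int_0^{t_*}\exp(-e^{-1/n}A^1_t)\dm A^1_t\le e^{4/n}.
\]
The part of the $j$th integral beyond $t_*$ is at most $\exp(-A^j_{t_*})$, whose
expectation is at most $1-s_{n,r}(w_j)$. Thus, for almost every fibre,
\[
\limsup_n\sum_ju_n(w_j)\le1+\sum_j(1-s_r(w_j)),
\]
and the right hand side tends to $1$ as $r\to1$. The same argument applies to
$\varphi$ and the function $\tilde u_n$ defined with $1-\chi_n$ in place of
$\chi_n$. Finally, $s_{n,r}\le u_n+\tilde u_n\le1$, so $u_n+\tilde u_n\to1$ almost
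everywhere. This proves \ref{i:sum}.
\end{proof}

\section{Counting functions}\label{sec:counting}

We now assume condition \ref{c:harmonic} of Theorem \ref{thm:main}, and also that
$\vartheta$ and $\varphi$ have degree at least $2$. Then $u$ is not identically $0$
or $1$, so $0<u<1$ on $\D$.

Let $[z]$ be the set of endpoints of the bolts which start at $z$. Let $\Omega_0$ be
the set of $z$ for which $[z]$ contains no critical point of $\vartheta$ or
$\varphi$, and no point of
$\vartheta^{-1}(\calE_\vartheta)\cup\varphi^{-1}(\calE_\varphi)$. Non-constant
analytic maps preserve null sets under images and preimages, so $\Omega_0$ has full
area.

\subsection{Discreteness}

Give a bolt $z_0,\dots,z_n$, $n\ge1$, the \emph{mass} $u(z_n)$ if its last step is
labelled $\vartheta$, and $1-u(z_n)$ otherwise. By \eqref{eq:main}, the bolts of
length one from a given point have total mass at most $1$, and the one-step
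extensions of a bolt have total mass at most that of the bolt. Consequently, a
family of bolts from one point, none of which extends another, has total mass at
most $1$.

\begin{lemma}\label{lem:discrete}
For each compact $K\subseteq\D$ there is $C_K$ such that, for every $z\in\Omega_0$,
at most $C_K$ bolts start at $z$ and end in $K$.
\end{lemma}

\begin{proof}
If both degrees are $2$, the fibres are the orbits of two half-turns of the
hyperbolic plane. These are distinct, since the pair is not degenerate. They
generate a discrete infinite dihedral group, and the claim follows.

So suppose that $\vartheta$ has degree at least $3$. We claim that there is $c>0$
such that
\begin{equation}\label{eq:gap}
u(w)+u(w')\le1-c\quad\text{if }w\in K\cap\Omega_0,\ w'\ne w,\
\vartheta(w')=\vartheta(w).
\end{equation}
Choose a closed disk $D\subseteq\D$ near which $\vartheta$ has three inverse branches
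with disjoint images, and let $c_1>0$ be the minimum of $u$ on the three images of
$D$. Apply Lemma \ref{lem:lift} to $w,w'$, and stop when $Y$ meets $D$ or leaves
$\D$. By optional stopping for each path, the final value of $1-u(Z^1)-u(Z^2)$ has
expectation $1-u(w)-u(w')$. By \eqref{eq:main} this value is non-negative, and it is
at least $c_1$ if $Y$ meets $D$. The probability of meeting $D$ is bounded below for
starting points in $\vartheta(K)$. This proves \eqref{eq:gap}.

A step labelled $\vartheta$ from $z_{j-1}$ to $z_j$, $j\ge2$, changes the mass from
$1-u(z_{j-1})$ to $u(z_j)$. By \eqref{eq:gap}, it lowers the mass by at least $c$ if
either end lies in $K$. So a bolt in $\Omega_0$ visits $K$ at most $2/c+3$ times.
Among the bolts of positive length from $z$ which end in $K$ and visit it exactly
$j$ times, none extends another. Each has mass at least $\min_K\min(u,1-u)$, so
their number is bounded.
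\end{proof}

In particular $\Omega_0$ contains no closed bolt, since one could run round it
repeatedly. For $z\in\Omega_0$ let $S_n(z)=\{w\in[z]:d(z,w)=n\}$. For $n\ge1$ split
this set into $S_n^\vartheta(z)$ and $S_n^\varphi(z)$ according to the label of the
last step. Then
\begin{equation}\label{eq:mass}
\sum_{w\in S_n^\vartheta(z)}u(w)+\sum_{w\in S_n^\varphi(z)}(1-u(w))\le1.
\end{equation}

\subsection{Decay of the counting functions}

\begin{proposition}\label{prop:decay}
For every $z_0\in\Omega_0$,
\[
\liminf_{n\to\infty}\sum_{w\in S_n(z_0)}(1-|w|)=0.
\]
\end{proposition}

We need a property of the positive superharmonic function $W=u(1-u)$.

\begin{lemma}\label{lem:infinite}
There are positive measures $\mu$ on $\D$ of arbitrarily large (possibly infinite)
total mass with $G_\mu\le W$.
\end{lemma}

\begin{proof}
For every $\mu$ we have $\int_\T G_\mu(r\zeta)\le\mu(\D)\log(1/r)$. Suppose first
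that $W$ has positive boundary values on a set of measure $\alpha>0$. The function
$\min(W,t\log(1/|z|))$ is a potential, and letting $r\to1$ shows that its mass is
at least $t\alpha$. Here $t>0$ is arbitrary.

Otherwise $W$ is itself a potential $G_\mu$, and $u|_\T$ is a non-constant
characteristic function. Then
$\int_\T W(r\zeta)=\sum_j(1-r^{2|j|})|\hat u(j)|^2$, so
\[
\mu(\D)\ge2\sum_j|j||\hat u(j)|^2\ge c\int_0^1\frac{\omega(t)}{t^2}\dm t,
\qquad\omega(t)=\int_\T|u(e^{it}\zeta)-u(\zeta)|^2.
\]
The last integrand takes only the values $0$ and $1$, so $\omega$ is subadditive. It
is also continuous and not identically zero. Hence $\omega(t)\ge ct$ for small $t$,
and $\mu(\D)=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $b_n$ denote the sum in the statement. By \eqref{eq:mass},
\begin{equation}\label{eq:W}
\sum_{w\in S_n(z_0)}W(w)\le1.
\end{equation}
A positive superharmonic function is at least $c(1-|w|)$, so $(b_n)$ is bounded.

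Put $G_n(z,z')=\sum_{w\in S_n(z)}G(w,z')$. We claim that
\begin{equation}\label{eq:symmetry}
G_n(z,z')=G_n(z',z),\qquad z,z'\in\Omega_0.
\end{equation}
For $F\ge0$ let $\calN_\vartheta F(z)$ be the sum of $F(w)$ over the points $w\neq z$
with $\vartheta(w)=\vartheta(z)$. This is the generalised counting function of
\cite{Mih}. By \eqref{eq:frostman}, applying $\calN_\vartheta$ to $G$ in the first
variable has the same effect as applying it in the second. Operators acting in
different variables commute. So applying a word in $\calN_\vartheta,\calN_\varphi$
in the first variable has the same effect as applying the reversed word in the
second. For $n\ge1$, $G_n$ is obtained by summing over the two alternating words of
length $n$, and \eqref{eq:symmetry} follows.

By Lemma \ref{lem:discrete}, the sets $S_n(z_0)$ eventually leave every compact set.
So on each $\D_r$, $r<1$, the function $G_n(z_0,\cdot)$ is harmonic and comparable
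to $b_n$ for all large $n$. Hence a subsequence of
\[
k_N=\frac1N\sum_{n<N}G_n(z_0,\cdot)
\]
converges, off the discrete set $[z_0]$, to a harmonic function $k\ge0$ on $\D$. It
suffices to show that $k=0$.

Let $z,z'\in\Omega_0\setminus[z_0]$ with $d(z,z')=1$. By \eqref{eq:symmetry},
\[
k_N(z)=\frac1N\sum_{d(z,w)<N}G(w,z_0)\le k_N(z')+\frac1NG_N(z_0,z').
\]
So $k(z)\le k(z')$. By symmetry and continuity, $k\circ\tau=k$ for every local
invariant $\tau$.

Suppose that $k$ is not constant. The measure
$\mathrm d\lambda=k^{-3/2}|\nabla k|^2\dm A$ is then equivalent to area and is
preserved by the local invariants. It is a multiple of the Riesz measure of the
positive superharmonic function $\sqrt k$, so $\int(1-|w|)\dm\lambda<\infty$. The
relation $w\in[z]$ on $\Omega_0$ is a countable disjoint union of graphs of Borel
restrictions of holonomies. Changing variables on each graph gives
\[
\int_{\D_{1/2}}\sum_{w\in[z]}(1-|w|)\dm\lambda(z)
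=\int_\D(1-|w|)\,\#([w]\cap\D_{1/2})\dm\lambda(w),
\]
which is finite by Lemma \ref{lem:discrete}. So $[z]$ is a Blaschke sequence for some
$z\in\Omega_0\setminus[z_0]$. By \eqref{eq:symmetry}, $\sum_nG_n(z_0,z)<\infty$, and
so $k(z)=0$. This is impossible for a non-constant harmonic function $k\ge0$.

Thus $k$ is constant. If $G_\mu\le W$, then $\mu$ has no atoms, and Fatou's lemma and
\eqref{eq:W} give
\[
\int k\dm\mu\le\sup_N\int k_N\dm\mu
=\sup_N\frac1N\sum_{n<N}\sum_{w\in S_n(z_0)}G_\mu(w)\le1.
\]
Lemma \ref{lem:infinite} now shows that $k=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The transfer operator}

We keep the assumptions of Section \ref{sec:counting}. Write $L^1(u)$ and $L^1(1-u)$
for the weighted spaces on $\T$. By \eqref{eq:boundary}, $|\vartheta'|$ is finite
almost everywhere on $\{u>0\}$, and
\[
T_\vartheta f=|\vartheta'|\,\big((\vartheta_*f)\circ\vartheta\big)-f
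\]
defines a bounded operator from $L^1(\T)$ to $L^1(u)$. This is the operator
$T_\vartheta$ of \cite{Mih}, acting between different spaces. By
\eqref{eq:frostman},
\begin{equation}\label{eq:TP}
T_\vartheta P_z=\sum_{w\in S_1^\vartheta(z)}P_w,\qquad z\in\Omega_0.
\end{equation}
Positive combinations of the kernels $P_z$, $z\in\Omega_0$, are dense in the positive
cone of $L^1(\T)$, so $T_\vartheta$ is a positive operator. For $f\ge0$,
\eqref{eq:boundary} gives $\int_\T u\,T_\vartheta f\le\int_\T(1-u)f$. Hence
$T_\vartheta$ induces a positive contraction from $L^1(1-u)$ to $L^1(u)$. In the same
way $T_\varphi$ is a positive contraction in the opposite direction. Therefore
\[
\bT(f_1,f_2)=(T_\vartheta f_2,T_\varphi f_1)
\]
is a positive contraction on $L^1(u)\oplus L^1(1-u)$, with the sum norm. Iterating
\eqref{eq:TP}, we get
\begin{equation}\label{eq:iterate}
\bT^n(P_z,P_z)=\Big(\sum_{w\in S_n^\vartheta(z)}P_w,\ \sum_{w\in S_n^\varphi(z)}P_w\Big),
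\qquad z\in\Omega_0,\ n\ge1.
\end{equation}

\begin{lemma}\label{lem:measure}
Let $\Sigma_j\subseteq\D$ satisfy $\sum_{w\in\Sigma_j}u(w)\le1$ and
$\sum_{w\in\Sigma_j}(1-|w|)\to0$. Then $\sum_{w\in\Sigma_j}P_w\to0$ in measure on
$\{\zeta\in\T:u(\zeta)>0\}$.
\end{lemma}

\begin{proof}
By the theorems of Fatou and Egorov, there are $\delta>0$ and a compact set
$E\subseteq\T$, omitting an arbitrarily small part of $\{u>0\}$, with the following
property. For each integer $M\ge1$ there is $y_M\in(0,1)$ such that
\[
u(z)\ge\delta\quad\text{if }1-|z|\le y_M\text{ and }\dist(z,E)\le2M(1-|z|).
\]
At most $1/\delta$ points of $\Sigma_j$ have $u(w)\ge\delta$. They tend to $\T$, so
the sum of their kernels tends to zero in measure.

Fix $M$, take $j$ large, and let $w$ be any other point of $\Sigma_j$. Put $y=1-|w|$
and $d=\dist(w,E)$. Then $d>My$ and $\int_EP_w\le Cy/d$. If $d<y_M$, let $w'$ be the
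point on the radius through $w$ with $1-|w'|=d/M$. Then $\dist(w',E)\le2d$, so
$u(w')\ge\delta$, and Harnack's inequality gives $u(w)\ge\delta My/(2d)$. Whether or
not $d<y_M$, we obtain
\[
\int_EP_w\le\frac{C\,u(w)}{\delta M}+\frac{C(1-|w|)}{y_M}.
\]
Sum over these points $w$, let $j\to\infty$, and then let $M\to\infty$.
\end{proof}

\subsection{Conclusion of the proof}

The function \eqref{eq:bolt} shows that \ref{c:complete} implies \ref{c:bolt}, and
\ref{c:bolt} clearly implies \ref{c:polar}.

Assume \ref{c:polar}. For a degenerate pair there is a half-turn $\tau$ such that
$z,\tau(z),z$ is a closed bolt for all but one $z$, and no set of area zero meets
all of these bolts. So the pair is not degenerate, and \ref{c:harmonic} follows from
Proposition \ref{prop:harmonic}.

Finally, assume \ref{c:harmonic}. If either function has degree $1$, then
\ref{c:complete} is trivial. Otherwise let $f\in L^1(\T)$ annihilate all the powers.
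Then $\vartheta_*f=\varphi_*f=0$, so $\bT(f,f)=-(f,f)$. By positivity,
$F=(|f|,|f|)$ satisfies $F\le\bT^nF$ for all $n$. Fix $z_0\in\Omega_0$ and put
$\mathbf P=(P_{z_0},P_{z_0})$. For $M>0$ we have
$F\le M\bT^n\mathbf P+\bT^n(F-M\mathbf P)_+$, and therefore
\[
\norm F\le\norm{\min(F,M\bT^n\mathbf P)}+\norm{(F-M\mathbf P)_+}.
\]
Let $n\to\infty$ along a subsequence given by Proposition \ref{prop:decay}. By
\eqref{eq:mass}, \eqref{eq:iterate}, Lemma \ref{lem:measure} (for $u$ and for $1-u$)
and dominated convergence, the first term on the right tends to zero. The second
tends to zero as $M\to\infty$. Hence $\int_\T|f|=\norm F=0$, which proves
\ref{c:complete}. \qed

\section{An example}\label{sec:example}

We prove Proposition \ref{prop:example}, working in $\C_+$. For $c=x+iy$ let
$t_c(z)=x-y^2/(z-x)$ be the half-turn about $c$, and let $I_c=[x-y,x+y]$. We will
choose a sequence of centres $c$ for which the intervals $I_c$ are disjoint and lie
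in $(0,1)$. By Klein's combination theorem, the $t_c$ generate a Fuchsian group
$\Gamma$ of the second kind, which is the free product of the groups
$\{\Id,t_c\}$. Each $t_c$ will be conjugated by a word in the earlier half-turns,
and the conjugate will be made a generator of one of two subgroups $G_1,G_2$. Then
$\Gamma=G_1*G_2$.

\subsection{The construction}

A \emph{tower} consists of the following data:
\begin{enumerate}[label=(\arabic*),itemsep=2pt]
\item an open interval $J\subseteq(0,1)$, its base, disjoint from the intervals $I_c$
chosen so far;
\item distinct elements $\gamma_1,\dots,\gamma_h$ of the group generated so far;
\item alternating labels $e_0,\dots,e_h\in\{1,2\}$ with
$\gamma_{i+1}\gamma_i^{-1}\in G_{e_i}$ for $1\le i<h$.
\end{enumerate}
Its \emph{levels} are the intervals $\gamma_i(J)$. We begin with one tower, for which
$J=(0,1)$, $h=1$ and $\gamma_1=\Id$.

At stage $n\ge1$ put $p_n=1/(n+4)$. First subdivide the bases so that every level is
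shorter than $1/n$, and every $|\gamma_i'|$ varies by a factor of at most $2$ on the
disk having the base as a diameter. Then bisect each base. For each half
$J=(x-\ell,x+\ell)$ choose the new centre $c=x+ip_n\ell$, and write $t=t_c$.

If $J$ is a left half, add $\gamma_ht\gamma_h^{-1}$ to $G_{e_h}$ and replace the list
by
\[
\gamma_1,\dots,\gamma_h,\gamma_ht,\dots,\gamma_1t.
\]
If $J$ is a right half, add $\gamma_1t\gamma_1^{-1}$ to $G_{e_0}$ and replace the list
by
\[
\gamma_ht,\dots,\gamma_1t,\gamma_1,\dots,\gamma_h.
\]
In both cases extend the labels alternately, and take the two components of
$J\setminus I_c$ as the bases of two new towers.

The new levels are disjoint. Up to finitely many points, they fill each
$\gamma_i(J)$ except for $\gamma_i([x-p_n^2\ell,x+p_n^2\ell])$, which is a proportion
at most $2p_n^2$ of it. Since $\sum2p_n^2<1$, the set $L$ of points which lie in a
level at every stage has positive measure.

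\subsection{Proof of Proposition \ref{prop:example}}

Each $G_e$ is generated by elements with fixed points, so $\C_+/G_e$ is simply
connected \cite{Arm}. The group is of the second kind, so the sum over an orbit of
the Green functions of $\C_+$ converges. By Myrberg's theorem \cite[Ch.~XI]{Tsuji},
this sum is the Green function of the quotient. Thus $\C_+/G_e$ is conformally a
disk, and the quotient map is a Blaschke product. Let $\vartheta$ and $\varphi$ be
these maps for $e=1$ and $e=2$.

A closed bolt gives a non-trivial element of $G_1*G_2$ which fixes its first point.
The elliptic fixed points of $\Gamma$ form a discrete set. So condition
\ref{c:polar} of Theorem \ref{thm:main} holds, and the pair is complete.

Let $u$ satisfy \eqref{eq:main}. Say that $z$ has type $1$ if $u(z)\le\frac12$, and
type $2$ if $u(z)\ge\frac12$. By \eqref{eq:main}, an elliptic fixed point of $G_e$ has
type $e$. So does any point whose $G_e$-orbit contains another point of type $3-e$.
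Consider a centre $c$ chosen at stage $n$, and the list $\gamma_1,\dots,\gamma_h$
before it is replaced. The points $\gamma_i(c)$ are distinct. Working along the list
from the elliptic point, we find that $\gamma_i(c)$ has type $e_i$ if $c$ lies over a
left half, and the other type $e_{i-1}$ if $c$ lies over a right half.

For $\xi\in\gamma_i(I_c)$, the distortion bound and the identity
\[
|\gamma(z)-\gamma(w)|^2=|\gamma'(z)\gamma'(w)||z-w|^2
\]
for M\"obius maps give $|\xi-\gamma_i(c)|\le2\operatorname{Im}\gamma_i(c)\le2/n$.
Moreover, for each of the two types, the corresponding intervals $\gamma_i(I_c)$
occupy a proportion at least $p_n/4$ of every level of the previous stage. Since
$\sum p_n=\infty$, L\'evy's conditional Borel--Cantelli lemma shows that almost every
$\xi\in L$ is a non-tangential limit of points of each type. By Fatou's theorem,
$u=\frac12$ almost everywhere on $L$. \qed

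\end{document}
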